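\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\Fbar}{\bar{\mathbb{F}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\epsilon}

\title{The symplectic group $\Sp_4(\F_p)$ as a Galois group over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a four-dimensional piece of the cohomology of an elliptic surface built from the identity
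$$(6x^2+3x+1)^2(15x^2-6x+1)=1+27x^4(20x^2+12x+5),$$
showing that $\Gal(\Qbar/\Q)$ acts on it through the whole of $\Sp_4(\Z_p)$ for all large $p\equiv\pm1$ mod $8$. Together with a twisting argument for the other primes, this proves that $\Sp_4(\F_p)$ is a Galois group over $\Q$ for all but finitely many $p$.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{zy1}, Zywina proves that $\mathrm{PSL}_2(\F_p)$ is a Galois group over $\Q$ for every prime $p\geq5$. The older method of Shih \cite{shih} twists a modular curve by an Atkin--Lehner involution, and works only when a suitable small integer is a quadratic non-residue mod $p$. Zywina escapes such conditions by using the second cohomology of an elliptic surface, where a Tate twist removes the cyclotomic character from the duality pairing.

In \cite{zy2} he goes on to treat many simple orthogonal groups, among them $\Omega_5(\F_p)=\PSp_4(\F_p)$ for all $p\geq 5$. Several other symplectic groups are known to occur. Jacobians of genus two curves give $\mathrm{GSp}_4(\F_p)$. Rigidity gives $\Sp_{2n}(\F_p)$ when $n$ is large compared with $p$ \cite{tv,dr}. Automorphic forms give $\PSp_{2n}(\F_{p^k})$ or $\mathrm{PGSp}_{2n}(\F_{p^k})$ for infinitely many unspecified $k$ \cite{kls}. Tang \cite{tang} constructs $p$-adic representations with Zariski dense image in $\Sp_{2n}$, by deforming residual representations with small image.

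This leaves the group $\Sp_4(\F_p)$ itself, the double cover of $\PSp_4(\F_p)$. The difficulty lies at the real place. Complex conjugation must preserve the symplectic form, whereas on a Jacobian, or on the representation attached to a Siegel modular form, it changes the sign of the form. In this paper I show that \emph{$\Sp_4(\F_p)$, and indeed $\Sp_4(\Z_p)$, is a Galois group over $\Q$ for all but finitely many $p$} (Theorem \ref{main}). I have not determined the finite exceptional set.

When $2$ is a non-residue mod $p$ one can adapt Shih's method, and we do this in section 5. The substance of the paper is the case $p\equiv\pm1$ mod $8$, which includes the primes that split completely in any given large number field. These primes are all treated by one motive, with Hodge numbers $(2,0,2)$, and so we also obtain geometric representations of $\Gal(\Qbar/\Q)$ with open image in $\Sp_4$. The motive is of the kind attached by Scholl \cite{sch} to noncongruence cusp forms of weight three. (Quaternionic symmetries of such motives were studied in \cite{alll}, where they make the image small.) We control its image by Serre's method \cite{se72}, which was carried over to $\mathrm{GSp}_4$ by Dieulefait \cite{die}. No points need to be counted: a degeneration at $5$ produces a Jacobi sum whose valuations have the wrong parity for any invariant subspace to exist. The last section explains why such a motive cannot be made to move in a family.

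\section{The local system described in detail}
We write $G_F$ for the absolute Galois group of a field $F$, and $\eps$ for the $p$-adic cyclotomic character. The symbol $(a,b)\in H^2(G_F,\pm1)$ is written additively; it vanishes when $a$ has the form $y^2-bz^2$. \emph{Until the end of section 4 we assume $p\equiv\pm1$ mod $8$, and we fix $\sqrt2\in\Z_p$.}

Let $K=\Q(x)$, and put
$$A=15x^2-6x+1,\qquad B=20x^2+12x+5.$$
We will use the identities
\begin{gather}
f:=(6x^2+3x+1)^2A=1+27x^4B, \label{belyi}\\
A=(3x-1)^2+6x^2,\qquad 2B=(5x+3)^2+A. \label{norms}
\end{gather}
Let $Y$ be the affine line over $\Q$ with the four roots of $AB$ removed, and let $\jmath:Y\to\Pj^1$ be the inclusion. Our local system on $Y$ will be a tensor product $v\otimes u$, in which each factor is a representation of $G_K$ only up to sign.

For the first factor, let $s^2=f/(f-1)$, so that $K(s)=K(\sqrt{3AB})$, and consider
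$$E:\ y^2=z^3+4z^2+2(1+s)z,\qquad j(E)=\frac{64(5-3s)^3}{(1+s)^2(1-s)}.$$
Let $E^*$ be the conjugate curve, with $-s$ in place of $s$. The quotient of $E^*$ by the point $(0,0)$ is $y^2=z^3-8z^2+8(1+s)z$, which is the twist of $E$ by $-2$. Hence there is a $2$-isogeny $\mu:E^*\to E$ with $\mu^*(dz/y)=\sqrt{-2}\,dz/y$. For $g\in G_K$ define $\kappa(g)\in\{0,1\}$ by $gs=(-1)^{\kappa(g)}s$, and put
$$v(g)=(\mu/\sqrt2)^{\kappa(g)}\circ g\ \in\ \mathrm{GL}(T_pE).$$

\begin{lemma}\label{classv}
We have $\det v=\eps$ and $v(g)v(h)=\pm v(gh)$. The signs form a cocycle, independent of $p$, of class $(2,3AB)$.
\end{lemma}
\begin{proof}
The determinant is given by the Weil pairing. Write $\mu_g=\mu^{\kappa(g)}$, and define $\nu(g)\in\{0,1\}$ by $g\sqrt{-2}=(-1)^{\nu(g)}\sqrt{-2}$. The element $\mu_g\circ{}^g\mu_h\circ\mu_{gh}^{-1}$ of $\mathrm{End}(E)\otimes\Q=\Q$ can be computed on differentials, and equals $(-1)^{\nu(g)\kappa(h)}(-2)^{\kappa(g)\kappa(h)}$. Thus
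$$v(g)v(h)=(-1)^{(\nu(g)+\kappa(g))\kappa(h)}v(gh),$$
and the class is $(-2\cdot3AB,3AB)=(2,3AB)$.
\end{proof}

The geometric monodromy of $v$ is classical. The function $s$ is a coordinate on $X_0(2)$, and $s\mapsto-s$ is the Fricke involution. So $f=s^2/(s^2-1)$ is a coordinate on the quotient of the upper half plane by the Fricke group $\Gamma_0(2)^+$. This quotient has elliptic points of orders $2$ and $4$ at $f=0$ and $f=1$, and a cusp at $f=\infty$. Up to sign, $v$ is geometrically the pullback of the tautological representation of $\Gamma_0(2)^+$, which is defined over $\Q(\sqrt2)$.

Equation (\ref{belyi}) accounts for all five zeros of $f'$. It shows that $f$ is a covering of orbifolds if we give order $2$ to the roots of $A$ and order $4$ to the roots of $B$. The projective image of $\pi_1(Y(\C))$ under $v$ is therefore a Fuchsian group
$$\Delta=\Z/2*\Z/4*\Z/2*\Z/4$$
with one cusp, whose stabilizer is generated by a loop around $\infty$.

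For the second factor, let $L$ be the field generated over $K$ by the square roots of
$$\theta_\pm=6B\pm3\sqrt{2AB}.$$
By (\ref{norms}), $\theta_+\theta_-=18B(5x+3)^2$, so $\sqrt A\in L$. Let $Q$ be the generalized quaternion group of order $16$, so that $D=Q/\pm1$ is dihedral of order $8$.

\begin{lemma}\label{classu}
The extension $L/K$ is regular, with group $D$. Its ramification index is $2$ at the roots of $A$, is $4$ at the roots of $B$, and is $1$ at all other points of $\Pj^1$. The obstruction to lifting $G_K\to D$ to $Q$ is $(2,3AB)$.
\end{lemma}
\begin{proof}
The field $K(\sqrt{2AB})$ is ramified exactly at the roots of $AB$. In it, the $\theta_\pm$ have valuation $1$ over the roots of $B$ and even valuation everywhere else. This gives the ramification indices. The action on $\pm\sqrt{\theta_\pm}$ embeds $\Gal(L/K)$ in $D$. Inertia at a root of $B$ has order $4$ and fixes $\sqrt A$, while inertia at a root of $A$ moves $\sqrt A$. So the geometric Galois group is already all of $D$.

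The obstruction is a case of a known formula (see \cite{led}), which we recover from Serre's theorem \cite{se84}. That theorem says that, for a separable extension of discriminant $d$, the Hasse invariant of the trace form is $w_2+(2,d)$, where $w_2$ is the second Stiefel--Whitney class of the permutation representation. The trace form of $K(\sqrt{\theta_+})/K$ is $\langle1,2AB,6B,6AB\rangle$. It has discriminant $2B$ and Hasse invariant $(2AB,A)+(6B,-A)$. The permutation representation is the sum of the trivial character, the character of $\sqrt{2AB}$, and the standard representation $\tau:D\to \mathrm{O}(2)$, whose determinant is the character of $\sqrt A$. Hence
$$w_2(\tau)=(6B,-A)+(2,2B).$$
Now $Q$ is the preimage in $\mathrm{Spin}(3)$ of $(\tau\oplus\det\tau)(D)$, so the obstruction is $w_2(\tau)+(A,A)$. By (\ref{norms}) we have $(2B,-A)=(-6,A)=0$. Also $(2,2)=(3,-2)=0$. The obstruction is therefore
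\begin{align*}
(3,-A)+(2,B)+(-1,A)&=(3,-1)+(-3,A)+(2,B)\\
&=(2,3)+(2,A)+(2,B).\qedhere
\end{align*}
\end{proof}

By the two lemmas, there is a continuous map $u:G_K\to Q$, lifting $G_K\to D$, with the same cocycle of signs as $v$. We are free to multiply $u$ by any quadratic character of $G_K$. Fix a faithful irreducible character of $Q$. It has degree $2$ and values in $\Z[\sqrt2]$, so, as $p$ is odd, it is realized by an embedding $Q\subset\SL_2(\Z_p)$. Then
$$W=v\otimes u$$
is a true representation of $G_K$, of rank $4$ over $\Z_p$. The product of the two alternating forms is a perfect symmetric pairing $W\times W\to\Z_p(1)$.

\begin{proposition}\label{localmon}
We can choose $u$, independently of $p$, so that $W$ is a lisse sheaf on $Y$ with the following local monodromy:
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
point & local monodromy & rank of invariants\\
\hline
root of $A$ & $\mathrm{diag}(1,1,-1,-1)$ & $2$\\
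root of $B$ & $\mathrm{diag}(1,1,i,-i)$ & $2$\\
$\infty$ & two Jordan blocks of size $2$, eigenvalue $-1$ & $0$\\
\hline
\end{tabular}
\end{center}
\end{proposition}
\begin{proof}
At a closed point of $Y$, inertia acts by $\pm1$. At a root of $A$, both factors have eigenvalues $\pm i$, which gives the first row. At a root of $B$, each factor has as eigenvalues a primitive eighth root of unity and its inverse, which gives the second row up to sign. These signs do not depend on $p$, since the geometric monodromy of $v$ and the character of $Q$ are defined over $\Q(\sqrt2)$. We remove the unwanted ones by multiplying $u$ by the character of the square root of a suitable polynomial.

At $\infty$, the first factor is plus or minus a nontrivial unipotent, and the second is $\pm1$. So it remains to find one more sign, and for this we use the real structure. Take $x=1$ as base point, and let $c$ be complex conjugation there. The upper half of the $x$-plane contains one root of $A$ and one root of $B$; let $\gamma$ be a simple loop in it around these two points. Then
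$$\gamma_\infty=\gamma c\gamma^{-1}c^{-1}$$
is a simple loop around all four roots. At $x=1$ the numbers $\theta_\pm$ are real and positive, so $u(c)=\pm1$. Hence $\gamma_\infty$ acts on $W$ as $[v(\gamma),v(c)]\otimes1$.

Suppose that $[v(\gamma),v(c)]$ had trace $+2$. Two matrices in $\mathrm{GL}_2$ whose commutator has trace $2$ have a common eigenvector. In our case it must span the unique line fixed by the commutator. So $\gamma$ would fix the cusp, and would be a power of $\gamma_\infty$ in $\Delta$. But in the abelianization $\Z/2\times\Z/4\times\Z/2\times\Z/4$ we have $\gamma=(1,1,0,0)$ and $\gamma_\infty=(1,1,1,1)$. This is a contradiction, so the trace is $-2$.
\end{proof}

\section{The cohomology of the local system}
The representation of $G_\Q$ which we wish to study is
$$M=H^1(\Pj^1_{\Qbar},\jmath_*W).$$
We write $\bar M=M\otimes\Fbar_p$ and $\bar W=W\otimes\Fbar_p$.

\begin{proposition}\label{rank}
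The $\Z_p$-module $M$ is free of rank $4$, and carries a perfect $G_\Q$-invariant alternating pairing $M\times M\to\Z_p$. Moreover $\bar M=H^1(\Pj^1_{\Qbar},\jmath_*\bar W)$.
\end{proposition}
\begin{proof}
The local monodromy at the finite points has order prime to $p$, and at $\infty$ there are no invariants even mod $p$. So $\jmath_*W$ has free stalks and its formation commutes with reduction mod $p^n$. The sheaf $\jmath_*\bar W$ has no $H^0$ and, by duality, no $H^2$. Its Euler characteristic is $4(2-5)+4\cdot2=-4$. This gives the first and last claims. By Poincar\'e duality for $\jmath_*$ on a curve \cite{del}, cup product is a perfect pairing into $H^2(\Pj^1_{\Qbar},\Z_p(1))=\Z_p$. It is alternating because the pairing on $W$ is symmetric.
\end{proof}

\begin{proposition}\label{hodge}
There are a finite set of primes $\Sigma\supset\{2,3,5\}$ and an integer $m\geq1$, both independent of $p$, such that for $p\notin\Sigma$:
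\begin{enumerate}
\item $M$ is unramified outside $\Sigma\cup\{p\}$;
\item the eigenvalues on $M$ of inertia at the primes of $\Sigma$ are $m$th roots of unity;
\item $M[1/p]$ is crystalline at $p$, with Hodge--Tate numbers $\{-1,-1,1,1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The field $L(s)=L(\sqrt6)$ is the function field of a smooth projective curve $C$ over $\Q(\sqrt6)$. By Lemma \ref{classu} and Riemann--Hurwitz, $C$ has genus $3$, and has $8$ geometric points over $\infty$. On $G_{L(s)}$, the map $v$ is the Tate module of $E$ and $u$ is a quadratic character. So $W$ restricts to $(T_pE')^{\oplus2}$, where $E'$ is a quadratic twist of $E$ not depending on $p$. Let $\pi:S\to C$ be the minimal elliptic surface of $E'$, and put
$$H=H^1(C_{\Qbar},R^1\pi_*\Q_p(1)).$$
Pullback embeds $M[1/p]$ in $H^{\oplus2}$, as a representation of $G_{\Q(\sqrt6)}$. Also $H$ is a subquotient of $H^2(S_{\Qbar},\Q_p(1))$, the other pieces of the Leray filtration being spanned by algebraic classes.

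Let $\Sigma$ consist of $2,3,5$ and the primes below those where $S$ has bad reduction. Then (1) is clear, and crystallinity follows from the comparison theorem \cite{fal}. At each prime of $\Sigma$, some open subgroup of inertia, independent of $p$, acts unipotently on the cohomology of $S$ \cite[Proposition 6.3.2]{ber}. This gives (2).

By Proposition \ref{localmon}, the only singular fibres of $S$ are eight fibres of types $I_n^*$ over $\infty$. Hence $\dim H=4\cdot3-4+2\cdot8=24$. On $C$, the functions $f$, $s$ and $j(E)$ have degrees $48$, $24$ and $72$. So $S$ has Euler number $72+8\cdot6=120$, whence $\chi(\mathcal O_S)=10$ and $p_g(S)=10-1+3=12$. Thus each of $1$ and $-1$ occurs $12$ times as a Hodge--Tate number of $H$, and there is no room for $0$. As $M$ is self-dual, (3) follows.
\end{proof}

We next compute $\bar M$ at the prime $5$. Fix an embedding $\Qbar\subset\Qbar_5$, a lift $\phi\in G_{\Q_5}$ of geometric Frobenius, and a homomorphism $\Z[i,1/5]\to\Fbar_p$.

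\begin{proposition}\label{five}
As a representation of $G_{\Q_5}$ we have $\bar M=\Pi_+\oplus\Pi_-$, with exact sequences
$$0\to\eta_\pm\eps\to\Pi_\pm\to\eta_\pm\to0,$$
such that:
\begin{enumerate}
\item on inertia, $\eta_+$ and $\eta_-$ are the two characters of order $4$;
\item some element of inertia acts as a nontrivial unipotent on both $\Pi_+$ and $\Pi_-$;
\item $\eta_+(\phi)=J$ and $\eta_-(\phi)=\bar J$, for some $J\in\Z[i]$ with $J\bar J=5$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the model $\Pj^1_{\Z_5}$ with coordinate $\xi=5x$. Modulo $5$,
$$5A=3\xi^2-6\xi+5\equiv3\xi(\xi-2),\qquad 5B=4\xi^2+12\xi+25\equiv4\xi(\xi-2).$$
So removing the closure of $\Pj^1-Y$ leaves a smooth model $\mathcal Y$ of $Y$, with special fibre $R=\Pj^1_{\F_5}-\{0,2,\infty\}$. Let $F$ be the completion of $K$ at the generic point of $R$. It has uniformizer $5$ and residue field $\F_5(\xi)$.

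\emph{Step 1: the restriction of $W$ to $G_F$.} By (\ref{belyi}), $s^2-1=1/(f-1)$ has valuation $5$. Hence $s\in F$, and we may take $s\equiv1$. Then $j(E)$ has valuation $-5$, so $E$ is a quadratic twist of a Tate curve whose parameter has valuation $5$. Let $T$ be the $p$-torsion of this Tate curve. It is an extension of $\F_p$ by $\F_p(1)$, on which inertia acts through a group of order $p$.

Next, $25\cdot2AB\equiv(2\xi(\xi-2))^2$, so $\sqrt{2AB}\in F$. For one choice of this square root,
$$5\theta_-\equiv(24-6)\,\xi(\xi-2)\equiv5A.$$
Modulo squares in $F$, therefore, $\theta_-=A$ and $\theta_+\theta_-=2B=A$. Thus $LF=F(\sqrt A)$, and $G_F$ has image of order $2$ in $D$. The preimage of this image in $Q$ is cyclic of order $4$, since $-1$ is the only involution in $Q$. We conclude that
$$\bar W|_{G_F}=T\otimes(\chi\oplus\chi^{-1}),$$
where $\chi^2$ is the character of $\sqrt A$. Since $A$ has valuation $-1$, the character $\chi$ has order $4$ on inertia. Write $\chi=\chi_0\chi_1$, with $\chi_1$ a ramified quartic character of $G_{\Q_5}$ and $\chi_0$ unramified.

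\emph{Step 2: nearby cycles.} By Step 1, $\bar W$ is tamely ramified along $R$. By Abhyankar's lemma and purity, it extends to a lisse sheaf on $\mathcal Y$ after a finite extension of $\Z_5$. So, over $R_{\Fbar_5}$, the nearby cycles $R\Psi(\jmath_*\bar W)$ form a lisse sheaf $\cW$ in degree $0$. This sheaf, with its action of $G_{\Q_5}$, is determined by its generic stalk. Thus $\cW=\cW_+\oplus\cW_-$, with
$$0\to\cL^{\pm1}(1)\otimes\chi_1^{\pm1}\to\cW_\pm\to\cL^{\pm1}\otimes\chi_1^{\pm1}\to0,$$
where $\cL$ is the rank one sheaf on $R$ defined by $\chi_0$. The fourth power of a generator of tame inertia acts on $\cW_\pm$ as $1+N$, where $N$ maps the quotient isomorphically to the subsheaf.

Geometrically $\cL^{2}$ is the character of $\sqrt{\xi(\xi-2)}$, so $\cL$ has local monodromy of order $4$ at $0$ and at $2$. The section $\xi=\infty$ is disjoint from the closures of the roots of $AB$. By Abhyankar's lemma again, $\cW$ has the same local monodromy at $\infty$ as $\bar W$. So, by Proposition \ref{localmon}, $\cL$ has local monodromy $-1$ there. Therefore $\cL$ is a quartic Kummer sheaf attached to a constant multiple of $\xi(\xi-2)$. Its compactly supported cohomology is one-dimensional and lies in degree $1$. Frobenius acts on it by a fourth root of unity times a Jacobi sum $J(\psi,\psi)$, with $\psi$ a quartic character of $\F_5^\times$. This is a Gaussian integer of norm $5$, and replacing $\cL$ by $\cL^{-1}$ conjugates it.

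It follows that the spaces $\Pi_\pm=H^1_c(R_{\Fbar_5},\cW_\pm)$ have all the stated properties.

\emph{Step 3: there is nothing else.} By proper base change, there are $G_{\Q_5}$-equivariant maps
$$H^1_c(R_{\Fbar_5},\cW)\to H^1(\Pj^1_{\Fbar_5},R\Psi(\jmath_*\bar W))=\bar M\to H^1(R_{\Fbar_5},\cW).$$
Their composite is the map which forgets supports. It is an isomorphism, because $\cL$ has nontrivial local monodromy at all three punctures. So $\Pi_+\oplus\Pi_-$ embeds in $\bar M$, and both spaces have dimension $4$.
\end{proof}

\section{Controlling the image}
Let $k$ be a number field unramified at $p$, and choose a prime of $\Qbar$ above $p$ inducing our map $\Z[i]\to\Fbar_p$. Each embedding $\tau:k\to\Qbar$ then gives a fundamental character $\omega_\tau$ of inertia at a prime of $k$ above $p$. We say that a character $G_k\to\Fbar_p^\times$ has \emph{exponents} $(a_\tau)$ if, on inertia at each prime above $p$, it is the product of the corresponding $\omega_\tau^{a_\tau}$.

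By Proposition \ref{hodge}(3), Fontaine--Laffaille theory \cite{fl} applies to $\bar M$ for $p\notin\Sigma$. We will use two of its consequences.
\begin{itemize}
\item The determinant of a $d$-dimensional $G_k$-stable subspace of $\bar M$ has exponents $a_\tau$ which are sums of $d$ terms $\pm1$.
\item Each character of inertia at $p$ occurring in $\bar M$ has the form $\omega_{12}^{\,b}$, where $\omega_{12}$ is a fundamental character of level $12$ and $b=\sum_{n=0}^{11}\pm p^n$.
\end{itemize}
The following lemma, in the manner of \cite{se72}, compares these exponents with the data at $5$.

\begin{lemma}\label{chars}
Fix a number field $k\subset\Qbar\cap\Q_5$ and an element $z\in\Z[i,1/5]^\times$. The following holds for all large $p$. Let $\lambda:G_k\to\Fbar_p^\times$ be a character such that $\lambda^m$ is unramified outside $p$, such that $\lambda$ has exponents $a_\tau$ with $|a_\tau|\leq2$, and such that $\lambda(\phi)=z$. Then the valuation of $z$ at either prime of $\Z[i]$ above $5$ is $\pm a_\tau$ for some $\tau$.
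\end{lemma}
\begin{proof}
Let $\mathfrak l$ be the prime of $k$ given by $k\subset\Q_5$, and write $\mathfrak l^h=(\alpha)$ with $h\geq1$. The character $\lambda^{2m}$ is unramified outside $p$ and trivial at the infinite places. Artin reciprocity, applied to $\alpha$, gives
$$z^{2mh}\equiv\prod_\tau\tau(\alpha)^{\pm2ma_\tau}$$
modulo our prime above $p$, the sign depending only on conventions. There are finitely many possible $(a_\tau)$, so for large $p$ this congruence is an equality in $\Qbar$. Take any valuation of $\Qbar$ in which $5$ has valuation $1$. Since $k_{\mathfrak l}=\Q_5$, exactly one $\tau(\alpha)$ is a non-unit, and it has valuation $h$. The lemma follows.
\end{proof}

\begin{proposition}\label{image}
For all sufficiently large $p\equiv\pm1$ mod $8$, the map $G_\Q\to\Sp(M)\cong\Sp_4(\Z_p)$ is surjective.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $k$ be either $\Q$, or a quadratic field unramified outside $\Sigma$ in which $5$ splits. There are finitely many such fields. I claim that, for large $p$, $G_k$ acts irreducibly on $\bar M$.

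If not, then, passing to an orthogonal complement if necessary, we find a stable subspace of dimension $d=1$ or $2$. It is stable under $G_{\Q_5}$. By Proposition \ref{five}(1) it is the sum of its intersections with $\Pi_+$ and $\Pi_-$, and by Proposition \ref{five}(2) each $\Pi_\pm$ contains just one stable line. So the possibilities are as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & subspace & determinant of $\phi$ & valuations above $5$\\
\hline
$1$ & $\eta_+\eps$ or $\eta_-\eps$ & $J/5$ or $\bar J/5$ & $\{0,-1\}$\\
$2$ & $\Pi_+$ or $\Pi_-$ & $J^2/5$ or $\bar J^2/5$ & $\{1,-1\}$\\
$2$ & $\eta_+\eps\oplus\eta_-\eps$ & $1/5$ & $\{-1,-1\}$\\
\hline
\end{tabular}
\end{center}
There are only eight possible values of $J$, so for large $p$ Lemma \ref{chars} applies to the determinant of our subspace. Its exponents are all congruent to $d$ mod $2$. Hence both valuations in the last column must be congruent to $d$ mod $2$, and this fails in every row.

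\emph{Step 2.} Now let $k$ be any quadratic field, with character $\kappa_k$, and suppose that $G_k$ acts reducibly on $\bar M$. Since $G_\Q$ acts irreducibly, Clifford theory gives $\bar M\cong\bar M\otimes\kappa_k$. In particular $k$ is unramified outside $\Sigma\cup\{p\}$.

If $k$ were ramified at $p$, then $\omega_{12}^{(p^{12}-1)/2}$ would be the ratio of two characters of inertia occurring in $\bar M$. But such a ratio is $\omega_{12}^{\,b}$ with
$$|b|\leq2(p^{12}-1)/(p-1)<(p^{12}-1)/2.$$
So $k$ is unramified at $p$.

If $5$ did not split in $k$, then twisting by $\kappa_k$ would exchange the two characters $\eta_\pm\eps$ in the socle of $\bar M|_{G_{\Q_5}}$. This would give $J^2=\bar J^2$ in $\Fbar_p$, whereas $J^2-\bar J^2=\pm8i$. So $5$ splits in $k$, and we have contradicted Step 1.

\emph{Step 3.} We use Mitchell's classification \cite{mit} (see also Tables 8.12 and 8.13 of \cite{bhr}). For $p>7$, a proper subgroup of $\Sp_4(\F_p)$ of order divisible by $p$ either
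\begin{itemize}
\item has a subgroup of index at most $2$ which is reducible over $\Fbar_p$, or
\item lies in a conjugate of $\mathrm{Sym}^3\SL_2(\F_p)$.
\end{itemize}
By Proposition \ref{five}(2), the mod $p$ image of $G_\Q$ contains an element of order $p$ with two Jordan blocks. This rules out the second case, in which all elements of order $p$ have a single block. Steps 1 and 2 rule out the first. So the mod $p$ image is $\Sp_4(\F_p)$. Finally, for $p\geq5$, no proper closed subgroup of $\Sp_4(\Z_p)$ maps onto $\Sp_4(\F_p)$ \cite[Lemme 1]{sevig}.
\end{proof}

\section{The remaining primes}
When $2$ is a non-residue, Richelot's isogeny can play the part of the Atkin--Lehner involution in \cite{shih}. This produces $\PSp_4$, and a second twist removes the obstruction to lifting.

\begin{proposition}\label{shih}
If $p\equiv\pm3$ mod $8$, then $\Sp_4(\Z_p)$ is a Galois group over $\Q$.
\end{proposition}
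\begin{proof}
\emph{Step 1: the family.} Let $V$ be the space of binary quadratic forms, with the discriminant as a quadratic form $q$ on it. Given a triangle $t=([G_1],[G_2],[G_3])$ in $\Pj(V)$, put $\delta=\det(G_1,G_2,G_3)$. The curve
$$C_t:\ y^2=\delta^{-1}G_1G_2G_3$$
depends only on $t$. Let $wt$ be the polar triangle of $t$ with respect to $q$. Its vertices are the Jacobian determinants $H_1,H_2,H_3$ of the pairs of $G_i$. Let $Z\subset\Pj(V)^3$ be the open set of triangles for which $C_t$ and $C_{wt}$ are smooth. The involution $w$ acts on $Z$, and commutes with the action of $\SL_2$.

Let $\cH$ be the $p$-adic Tate module of the Jacobian of $C_t$, as a lisse sheaf on $Z_{\Qbar}$. We fix a basis of $\Z_p(1)$, so that the Weil pairing on $\cH$ has values in $\Z_p$. We need three facts.
\begin{enumerate}
\item \emph{The monodromy group of $\cH$ is $\Sp_4(\Z_p)$.} Over the field generated by the six roots, $C_t$ is a quadratic twist of the generic curve $y^2=\prod(z-r_n)$. That curve has monodromy $\Sp_4(\Z_p)$ for odd $p$ \cite{ac}, and this group is perfect, so the twist does not matter.
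\item \emph{There is an isomorphism $w^*\cH\to\cH$ which multiplies the pairing by $2$.} Richelot's isogeny \cite[Chapter 9]{cf} relates $y^2=G_1G_2G_3$ to $\delta y^2=H_1H_2H_3$. Twist both curves by $\delta$, and note that $\det(H_1,H_2,H_3)$ is a constant multiple of $\delta^2$.
\item \emph{The action of $\SL_2(\Qbar)$ on $Z_{\Qbar}$ lifts to $\cH$, with $-1$ acting as $-1$.} Indeed $\SL_2$ acts on the family by substitution, and $-1$ gives the hyperelliptic involution because $y$ has weight $3$.
\end{enumerate}

\emph{Step 2: the first twist.} Let $k$ be the quadratic subfield of $\Q(\mu_p)$, and for $\sigma\in G_\Q$ let $e(\sigma)\in\{0,1\}$ be $0$ exactly when $\sigma$ fixes $k$. As $2$ is a non-residue, $2^{e(\sigma)}\eps(\sigma)$ is a square in $\Z_p^\times$; choose its square root continuously in $\sigma$. Using (2), and dividing by this square root, we lift the automorphism $w^{e(\sigma)}\sigma$ of $Z_{\Qbar}$ to an isometry $\tilde\sigma$ of $\cH$.

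By (1), an isometric lift of an automorphism of $Z_{\Qbar}$ is unique up to sign. Hence
$$\tilde\sigma\tilde\tau=\beta(\sigma,\tau)\,\widetilde{\sigma\tau}$$
for a continuous cocycle $\beta$ with values in $\pm1$. For the same reason $\tilde\sigma g\tilde\sigma^{-1}=\pm\sigma(g)$ for $g\in\SL_2(\Qbar)$. This last sign is a character of the perfect group $\SL_2(\Qbar)$, so it is trivial.

\emph{Step 3: the second twist.} Every class in $H^2(G_\Q,\pm1)$ is the class of a quaternion algebra, and so comes from $H^1(G_\Q,\mathrm{PGL}_2)$. Thus there is a locally constant map $\sigma\mapsto g_\sigma\in\SL_2(\Qbar)$ with
$$g_\sigma\,\sigma(g_\tau)=\beta(\sigma,\tau)\,g_{\sigma\tau}.$$
By (3), the two occurrences of $\beta$ cancel, and $\sigma\mapsto g_\sigma\tilde\sigma$ is a continuous action of $G_\Q$ on $(Z_{\Qbar},\cH)$ by isometries. Descent gives a form $Z'$ of $Z$ over $\Q$, and a homomorphism $\pi_1(Z')\to\Sp_4(\Z_p)$ which is already surjective on the geometric fundamental group.

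\emph{Step 4: specialization.} The $g_\sigma$ twist $(V,q)$ into a quadratic space $(V',q')$ over $\Q$. The variety $Z'$ parametrizes triangles in $\Pj(V'\otimes k)$ which are polar to their own conjugates. These are the triples of lines which are pairwise orthogonal for the Hermitian form on $V'\otimes k$ extending $q'$. A generic such triple is given by a line in $V'\otimes k$ and a line in the orthogonal plane. So $Z'$ is rational over $\Q$. The Frattini subgroup of $\Sp_4(\Z_p)$ is open, so Hilbert's irreducibility theorem gives a point of $Z'(\Q)$ at which the image is still $\Sp_4(\Z_p)$ \cite[\S10.6]{semw}.
\end{proof}

Propositions \ref{image} and \ref{shih} cover all the odd classes mod $8$, and so we have proved:

\begin{theorem}\label{main}
For all but finitely many primes $p$, the groups $\Sp_4(\Z_p)$ and $\Sp_4(\F_p)$ are Galois groups over $\Q$.
\end{theorem}

\begin{corollary}
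There is an integer $N_0$ such that $\Sp_4(\Z/N\Z)$ is a Galois group over $\Q$ for every $N$ prime to $N_0$.
\end{corollary}
\begin{proof}
For $p\geq5$ the only finite simple quotient of $\Sp_4(\Z_p)$ is $\PSp_4(\F_p)$. So, by Goursat's lemma, the extensions given by the theorem for distinct $p$ are linearly disjoint.
\end{proof}

\section{Concluding remarks}
Section 5 works with a family, while sections 2--4 depend on one special polynomial. One may ask whether a family of symplectic motives of weight zero could replace $M$, and whether there is an analogue of $M$ in rank two. Both questions meet the same constraint.

\subsection{Families}
Complex conjugation acts on the Betti realization of a motive over $\Q$ as a linear involution which reverses the Hodge decomposition.

\begin{proposition}\label{parity}
Let $H=\bigoplus H^{a,-a}$ be a complex symplectic space in which $H^{a,-a}$ and $H^{-a,a}$ are in perfect duality for each $a$. Suppose that an involution $c\in\Sp(H)$ exchanges these two subspaces for each $a$. Then every $H^{a,-a}$ has even dimension.
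\end{proposition}
\begin{proof}
The form $\langle y,cz\rangle$ on $H^{a,-a}$ is nondegenerate. It is alternating, since $\langle z,cy\rangle=\langle cz,y\rangle=-\langle y,cz\rangle$.
\end{proof}

In rank four, the Hodge numbers are therefore either $h^{0,0}=4$, or $h^{a,-a}=h^{-a,a}=2$ for some $a\geq1$. In both cases Griffiths transversality forces the Hodge filtration to be locally constant in any family. So the rigidity of $M$ is unavoidable, and our argument gives no regular extension of $\Q(t)$ when $p\equiv\pm1$ mod $8$.

\subsection{Smaller rank}
In rank two, Proposition \ref{parity} allows only the Hodge type $(0,0)$, for which the Galois image is expected to be finite. Thus the method offers nothing for $\SL_2(\F_p)=\Sp_2(\F_p)$, and rank four is the first in which it can succeed.

\subsection{The exceptional primes}
Any odd prime excluded from Theorem \ref{main} is $\pm1$ mod $8$. It is $7$, or lies in $\Sigma$, or divides the norm of one of the finitely many nonzero differences which arise in Lemma \ref{chars}. Listing these primes would require explicit values of $\Sigma$ and $m$, and so a study of the reduction of $S$, particularly at $2$. I have not carried this out.

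\end{document}
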